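\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[all,cmtip]{xy}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newcommand{\pf}{\noindent{\it Proof:\ \ }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1:}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\pr}{\mathrm{pr}}
\numberwithin{equation}{section}

\title{Global conification and complete quaternionic K\"ahler manifolds of arbitrary homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
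\noindent
We strengthen the conification theorem of Alekseevsky, Cort\'es and Mohaupt
for hyper-K\"ahler manifolds with a rotating Killing vector field. Exactly one
of its three non-vanishing assumptions is needed, and completeness of the
resulting quaternionic K\"ahler metric can be tested on the initial manifold.
Our main result is that the construction is global and complete on a suitable
disc bundle in the cotangent bundle of any Stein or projective manifold $S$.
It gives complete quaternionic K\"ahler metrics of negative scalar curvature
on $T^*S$ if $S$ is Stein, and on $T^*S\otimes L^{-k}$ if $S$ is projective,
$L$ is ample and $k$ is large. Consequently, for $n\ge2$, every connected
countable CW complex of dimension at most $n$ is homotopy equivalent to a
complete Riemannian $4n$-manifold with holonomy $\mathrm{Sp}(n)\mathrm{Sp}(1)$.
In particular, every countable group is the fundamental group of such a manifold.
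\end{abstract}

\section*{Introduction}

The conification theorem \cite[Theorem 2]{ACM}, which extends work of Haydys
\cite{Ha}, starts from a pseudo-hyper-K\"ahler manifold $(M,g)$, a Killing
vector field $Z$ rotating two of the complex structures, and a Hamiltonian
$-f$ of $Z$. By way of a circle bundle $P$ it produces a hyper-K\"ahler cone
$\hat M$ and a quaternionic K\"ahler manifold $\bar M$:
\[
\xymatrix{
P^{4n+1}\ar[d]_{S^1}\ar[r] & \hat M^{4n+4}\ar[d]^{\bH^*}\\
M^{4n}\ar@{|->}[r] & \bar M^{4n}.
}
\]
The three functions $g(Z,Z)$, $f$ and $f_1=f-\frac12g(Z,Z)$ are required to
have no zeros. The global existence of the quotients is a further hypothesis,
and the theorem makes no statement about completeness. The purpose of this
paper is to obtain a global and complete version for a large class of initial
data.

The passage from $M$ to $\bar M$, known as the HK/QK correspondence, is by now
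well understood locally. There is a twistor description \cite{Hi2}, a formula
for the metric \cite{ACDM,Dy} and a description as a twist \cite{MS}.
Completeness has been proved for c-map spaces and for classes of their one-loop
deformations \cite{CHM,CDS}, and this has led to aspherical examples with an end
of finite volume \cite{CRT}. Other sources of complete quaternionic K\"ahler
manifolds of negative scalar curvature include locally symmetric spaces,
Alekseevsky's homogeneous spaces \cite{Al}, quotient constructions \cite{Ga},
LeBrun's metrics on $\bR^{4n}$ \cite{Le} and several four-dimensional families,
see e.g.\ \cite{Pe,CS}. As far as we know, none of these constructions allows
one to prescribe the fundamental group or the homotopy type.

We first show in Theorem \ref{conifThm} that the conification is
hyper-K\"ahler precisely where $f_1\neq0$. It therefore extends across $f=0$,
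where the Euler field becomes light-like. Theorem \ref{complThm} gives a
necessary and sufficient condition for the completeness of $\bar M$. These two
steps are elementary. The second uses the twist picture of Macia and Swann
\cite{MS}, and zeros of $Z$ have been admitted before, see \cite{Hi2,Bo} and
also \cite{Dy}. What matters for us is that the level $f=0$ lies at infinite
distance in $\bar M$. A very small, incomplete hyper-K\"ahler manifold can
therefore give rise to a complete quaternionic K\"ahler manifold.

The main result, Theorem \ref{mainThm}, applies this to the metrics of Feix
\cite{Fe} and Kaledin \cite{Ka}, which are defined near the zero section of the
cotangent bundle of a real-analytic K\"ahler manifold $S$. The closest earlier
work is that of Bor\'owka \cite{Bo}, based on \cite{BC}. She constructs and
classifies quaternionic K\"ahler metrics in a \emph{neighbourhood} of a
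half-dimensional fixed point set $S$ of a circle action, and relates them to
the Feix--Kaledin metric by the HK/QK correspondence. We obtain \emph{complete}
metrics, for all sufficiently small values of the parameter, whenever $S$ is
complete and uniformly analytic and an integrality condition holds. For
non-compact $S$ this requires a uniform lower bound for the size of the
Feix--Kaledin neighbourhood.

In the last section we prove that all projective manifolds and all Stein
manifolds admit such data (Corollary \ref{projCor} and Theorem \ref{SteinThm}).
Together with the theorems of Eliashberg and Gompf, this determines the homotopy
types of complete quaternionic K\"ahler manifolds of negative scalar curvature:
\emph{they are exactly those of the countable finite-dimensional CW complexes}
(Corollary \ref{homCor}). All our examples are non-compact, and we make no claim
about the existence problem in finite volume.

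\section{Conification across the light cone}\label{conifSec}

Let $(M,g,J_1,J_2,J_3)$ be a pseudo-hyper-K\"ahler manifold of dimension $4n$
and signature $(4k,4\ell)$, with $J_1J_2=J_3$ and
$\omega_\alpha=g(J_\alpha\cdot,\cdot)$. Let $Z$ be a Killing vector field and
$f$ a function such that
\[ df=-\iota_Z\omega_1,\qquad \cL_ZJ_2=-2J_3 .\]
Then $\cL_Z\omega_2=-2\omega_3$ and $\cL_Z\omega_3=2\omega_2$. We put
\[ \beta_0:=g(Z,\cdot),\qquad \beta_\alpha:=\iota_Z\omega_\alpha,\qquad
f_1:=f-\tfrac12g(Z,Z).\]
Nothing is assumed about the zeros of $Z$, $g(Z,Z)$, $f$ or $f_1$.

Let $\pr:P\to M$ be a principal bundle for a circle group $\bR/\lambda\bZ$,
$\lambda>0$, with fundamental vector field $X_P$ and a connection $\eta$ such
that $d\eta=\omega_1-\frac12d\beta_0$. Pull-backs are mostly omitted from the
notation. Let $Z_1$ be the lift of $Z$ with $\eta(Z_1)=f_1$. We define
\[ \theta_1:=\eta+\tfrac12\beta_0,\qquad \theta_2:=\tfrac12\beta_3,\qquad
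\theta_3:=-\tfrac12\beta_2,\qquad \theta:=\sum\theta_\alpha i_\alpha,\]
where $i_1=i,i_2,i_3$ are the standard imaginary quaternions. On
$\tilde M:=\bH^*\times P$, with coordinate $q$ on the first factor, consider
\[ \Theta:=f\,\mathrm{Im}(dq\,\bar q)+q\,\theta\,\bar q,\qquad V:=e-Z_1,\]
where $e$ generates the flow $q\mapsto qe^{it}$. The vector field $V$ has no
zeros. We write $\hat M$ for its space of integral curves if this is a quotient
manifold, and for a local space of integral curves otherwise. Where $f\ne0$,
the components of $d\Theta$ are the two-forms used in \cite{ACM}.

\begin{Th}\label{conifThm}
The components of $d\Theta$ descend to exact two-forms $\hat\omega_\alpha$ on
$\hat M$, and the radial vector field of $\bH^*$ descends to a vector field $\xi$.
\begin{enumerate}
\item[(i)] On $\{f_1\neq0\}$ the $\hat\omega_\alpha$ are the K\"ahler forms of a
pseudo-hyper-K\"ahler metric $\hat g$. Its signature is $(4k+4,4\ell)$ where
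$f_1>0$ and $(4k,4\ell+4)$ where $f_1<0$. With $D$ its Levi-Civita connection,
\[ D\xi=\mathrm{Id},\qquad \hat g(\xi,\xi)=2f|q|^2 .\]
\item[(ii)] At every point where $f_1=0$, all three forms $\hat\omega_\alpha$ are
degenerate.
\end{enumerate}
\end{Th}

\pf We proceed in three steps.

\claim{1} $\Theta(V)=0$ and $\cL_V\Theta=0$.

By Cartan's formula, $d\theta=\omega:=\sum\omega_\alpha i_\alpha$. Moreover
$\theta(Z_1)=fi$, so that $\Theta(e)=fqi\bar q=\Theta(Z_1)$. Next,
\[ \cL_{Z_1}\theta_1=df+\iota_Z\omega_1=0,\qquad
\cL_{Z_1}\theta_2=-2\theta_3,\qquad \cL_{Z_1}\theta_3=2\theta_2,\]
that is, $\cL_{Z_1}\theta=[i,\theta]$. Since $Zf=0$ and $e$ preserves
$dq\,\bar q$, we get $\cL_e\Theta=q[i,\theta]\bar q=\cL_{Z_1}\Theta$. This
proves Claim 1. Hence $\Theta$ descends to $\hat M$. So do $f$, $f_1$, $|q|$ and
the radial vector field, which are invariant under $V$.

Left multiplication by $b\in\bH^*$ preserves $V$ and pulls $\Theta$ back to
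$b\Theta\bar b$. It thus changes the triple $d\Theta$ by a rotation and the
factor $|b|^2$, and it suffices to work at a point $(1,p)$. There we consider
the hyperplane
\[ W:=\bH\oplus\ker\eta_p\cong\bH\oplus T_{\pr(p)}M\]
of $T_{(1,p)}\tilde M$. It is a left $\bH$-module, with $i_\alpha$ acting as
$J_\alpha$ on the second summand.

\claim{2} $d\Theta|_W=\sum G(i_\alpha\cdot,\cdot)\,i_\alpha$, where $G$ is the
symmetric bilinear form with
\begin{equation}\label{GEq}
G(u,u)=g(v-aJ_1Z,\,v-aJ_1Z)+2f_1|a|^2,\qquad u=(a,v)\in W .
\end{equation}

Put $\vartheta:=\frac12df+\theta$. Differentiating $\Theta$ and setting $q=1$
gives
\begin{align}
d\Theta&=df\wedge\mathrm{Im}\,dq-f\,dq\wedge d\bar q+dq\wedge\theta
-\theta\wedge d\bar q+\omega\nonumber\\
&=\omega-f\,dq\wedge d\bar q-dq\wedge\bar\vartheta-\vartheta\wedge d\bar q .
\label{dThetaEq}
\end{align}
On $W$ we have $2\vartheta=-\beta_1+\beta_0i_1+\beta_3i_2-\beta_2i_3$. In terms of
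the Euclidean scalar product of $\bH$ this means
\[ \langle a,\vartheta(v)\rangle=-\tfrac12g(aJ_1Z,v)\qquad(a\in\bH).\]
In particular $\vartheta|_W$ is $\bH$-linear, as is $dq|_W$. Now let
$\phi,\phi':W\to\bH$ be $\bH$-linear and put
$B(u,u')=\langle\phi u,\phi'u'\rangle+\langle\phi'u,\phi u'\rangle$. The identity
$\sum\langle i_\alpha x,y\rangle i_\alpha=\frac12(y\bar x-x\bar y)$ yields
\[ \sum B(i_\alpha\cdot,\cdot)\,i_\alpha
=-\tfrac12(\phi\wedge\bar\phi'+\phi'\wedge\bar\phi).\]
Applying this to \eqref{dThetaEq}, we obtain the asserted expression for
$d\Theta|_W$ with
\begin{equation}\label{G2Eq}
G(u,u)=g(v,v)+2f|a|^2+4\langle a,\vartheta(v)\rangle .
\end{equation}
Completing the square in $v$ gives \eqref{GEq} and proves Claim 2.

If $f_1=0$, then $G$ has rank $4n$. As $W$ is a hyperplane, each component of
$d\Theta$ has rank at most $4n+2<\dim\hat M$. This proves (ii).

If $f_1\neq0$, then $W$ is complementary to $V$, because $\eta(V)=-f_1$. The map
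$(a,v)\mapsto(a,v-aJ_1Z)$ is an $\bH$-linear automorphism of $W$. So $G$ is
hyper-Hermitian, non-degenerate and of the stated signature. Therefore the
$\hat\omega_\alpha$ are at each point the fundamental forms of a hyper-Hermitian
structure $(\hat g,\hat J_\alpha)$. This structure is smooth, since it is
determined by $\hat\omega_\alpha(\hat J_\beta\cdot,\cdot)=\hat\omega_\gamma$, for
cyclic $(\alpha,\beta,\gamma)$, and $\hat g=-\hat\omega_1(\hat J_1\cdot,\cdot)$.
By Hitchin's lemma \cite[Lemma 6.8]{Hi1}, whose proof holds in any signature, an
almost hyper-Hermitian structure with closed fundamental forms is hyper-K\"ahler.

\claim{3} $\hat g(\xi,\cdot)=d(f|q|^2)$ and $D\xi=\mathrm{Id}$.

By \eqref{G2Eq}, $G((1,0),(a,v))=2f\,\mathrm{Re}\,a+df(v)$. This is the first
equation at $q=1$, and both of its sides are multiplied by $|b|^2$ under left
multiplication by $b$. Hence $D\xi$ is symmetric and $\hat g(\xi,\xi)=2f|q|^2$.
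Finally $\cL_\xi\hat\omega_\alpha=2\hat\omega_\alpha$ implies
$\cL_\xi\hat g=2\hat g$, so that $D\xi=\mathrm{Id}$.
\qed

\section{Completeness of the quaternionic K\"ahler quotient}

In dimension four, quaternionic K\"ahler means half-conformally flat and
Einstein. The reduced scalar curvature is $\nu=\mathrm{scal}/(4n(n+2))$. We use
the following theorem of Swann \cite{Sw}, normalised as in
\cite[Sections 1 and 2]{ACDM}. Let $\hat g$ be a pseudo-hyper-K\"ahler metric
and $\xi$ a vector field with $D\xi=\mathrm{Id}$ and $\hat g(\xi,\xi)\neq0$. Then
the restrictions of $\hat g/|\hat g(\xi,\xi)|$ and of
$\mathrm{span}\{\hat J_\alpha\}$ to $(\bH\xi)^\perp$ induce a quaternionic
pseudo-K\"ahler structure on the local leaf spaces of $\bH\xi$, with
$\nu=4\,\mathrm{sgn}\,\hat g(\xi,\xi)$.

\begin{Def}
The data of Section \ref{conifSec} are called {\sf regular} if $Z_1$ generates a
free and proper action of $\bR$ or of a circle $\bR/T\bZ$ on $P$. We then denote
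the quotient map by $\overline{\pr}:P\to\bar M$.
\end{Def}

The flow of $Z$ multiplies $\omega_2+i\omega_3$ by $e^{2it}$, so that
$T\in\pi\bZ$. For regular data $V$ therefore generates a free and proper action
of $\bR$ or of $\bR/(T\bZ\cap2\pi\bZ)$. Thus $\hat M$ is globally defined, and
$\bar M=\hat M/\bH^*$. Note also that $\cL_{Z_1}\eta=0$. Where $f_1\ne0$, the
distribution $\ker\eta$ is consequently a principal connection for both $\pr$ and
$\overline{\pr}$. It identifies $T_{\pr(p)}M$ with $T_{\overline{\pr}(p)}\bar M$.

\begin{Th}\label{complThm}
Assume that the data are regular and that $f$ and $f_1$ have no zeros. Then
$\bar M$ has a quaternionic pseudo-K\"ahler structure $(\bar g,Q)$ with
$\nu=4\,\mathrm{sgn}f$. Under the above identification, $Q$ corresponds to
$\mathrm{span}\{J_\alpha\}$ and $\bar g$ to
\begin{equation}\label{gfEq}
g_f:=\frac1{2|f|}\Big(g-\frac1{2f}\sum_{a=0}^3\beta_a^2\Big).
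\end{equation}
If $g_f$ is positive definite, then $(\bar M,\bar g)$ is complete if and only if
$(M,g_f)$ is complete.
\end{Th}

For nowhere null $Z$, formula \eqref{gfEq} is due to \cite{ACDM,MS}.

\medskip
\pf In $W$ the subspace $\bH\xi$ is $\bH\oplus0$. By \eqref{G2Eq},
\[ G(u,u)=2f\,\big|a+f^{-1}\vartheta(v)\big|^2+g(v,v)-\frac2f|\vartheta(v)|^2 .\]
The first summand is the contribution of the $\bH\xi$-component of $u$, and the
rest is that of the orthogonal component. Since
$4|\vartheta(v)|^2=\sum\beta_a(v)^2$ and $\hat g(\xi,\xi)=2f$ at $q=1$, Swann's
theorem gives the first assertions.

A Riemannian manifold is complete if and only if every smooth curve
of finite length, defined on $[0,1)$, has a limit at $1$. Suppose that $g_f$ is
complete. Then so is $\pr^*g_f+\eta^2$. Indeed, a curve of finite length in $P$
projects to a convergent curve, and over a small neighbourhood of the limit the
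metric is uniformly equivalent to a product metric with complete fibre. A curve
of finite length in $\bar M$ has a lift to $P$, defined on all of $[0,1)$, which
is tangent to the principal connection $\ker\eta$. The lift has the same length.
So it converges, and so does the given curve.

The converse follows by exchanging the two fibrations and using the metric
$\overline{\pr}^*\bar g+(\eta/f_1)^2$.
\qed

Suppose now that $g$ is positive definite. On $\{f<0\}$ we have $f_1<0$ and
\begin{equation}\label{lowerEq}
g_f\ \ge\ \frac{g}{2|f|}+\frac14\,(d\log|f|)^2 .
\end{equation}

\begin{Cor}
If $g$ is positive definite and complete, and the data are regular over
$\{f<0\}$, then the quaternionic K\"ahler manifold associated with $\{f<0\}$ is
complete and has negative scalar curvature.
\end{Cor}

\pf By \eqref{lowerEq}, along a curve of finite $g_f$-length the function $f$
stays in a compact subset of $(-\infty,0)$. Hence the curve has finite
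$g$-length and converges in $\{f<0\}$.
\qed

The zero set of $f$, which is excluded in \cite{ACM}, is the boundary at infinity
of $\bar M$. Recall from \cite{Bi} that a \emph{quaternionic contact structure}
is a distribution of corank three which is locally the kernel of three one-forms
whose differentials restrict to the fundamental forms of a positive definite
hyper-Hermitian structure on it.

\begin{Prop}\label{qcProp}
Let the data be regular, $g$ positive definite and $n\ge2$. If $Z$ has no zeros
on $\{f=0\}$, then $\Sigma=\{f=0\}\subset\bar M$ is a hypersurface, on which the
distribution $\cH$ corresponding to $(\bH Z)^\perp$ is a quaternionic contact
structure. Near $\Sigma$, on the side $f<0$,
\[ \bar g=\frac{1}{2|f|}\,g|_{(\bH Z)^\perp}+\frac{|f_1|}{2f^2}\,g|_{\bH Z}.\]
\end{Prop}

\pf Near $\Sigma$ neither $df=-\beta_1$ nor $f_1$ vanishes. The formula is
\eqref{gfEq}, because $\sum\beta_a^2=g(Z,Z)\,g|_{\bH Z}$. Let $\sigma$ be a local
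section of $\overline{\pr}$ over $\Sigma$. Since $\theta(Z_1)=fi=0$ over $\Sigma$,
the kernel of $\sigma^*\theta$ in $T\Sigma$ corresponds to the common kernel of
the $\beta_a$. It is thus $\cH$. If $u\in\cH$ corresponds to
$v\in(\bH Z)^\perp$, then $d\sigma(u)$ projects into $v+\bR Z$. Hence
$d\sigma^*\theta_\alpha=\sigma^*\omega_\alpha$ restricts on $\cH$ to
$\omega_\alpha|_{(\bH Z)^\perp}$.
\qed

\section{Conification of cotangent bundles}

Let $(S,g_S)$ be a connected K\"ahler manifold of complex dimension $n\ge1$, with
K\"ahler form $\omega_S=\frac i2\sum g_{j\bar k}\,dz^j\wedge d\bar z^k$. We write
$\Delta^m\subset\bC^m$ for the open unit polydisc. The following notion is an
analytic variant of the bounded geometry of Cheng and Yau \cite{CY}.

\begin{Def}\label{uaDef}
The metric $g_S$ is {\sf uniformly analytic} with constant $\Lambda$ if every
point of $S$ is the centre of a holomorphic chart with image $\Delta^n$ in which
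$(g_{j\bar k})=\gamma(z,\bar z)$ for a holomorphic map
$\gamma:\Delta^{2n}\to\mathrm{GL}(n,\bC)$ with operator norms
$\|\gamma\|,\|\gamma^{-1}\|\le\Lambda$.
\end{Def}

\begin{Def}
A submanifold $S$ of a quaternionic K\"ahler manifold is {\sf totally complex} if
there is a section $I$ of $Q|_S$ with $I^2=-\mathrm{Id}$ and $I(TS)=TS$, such that
$J(TS)\perp TS$ for all $J\in Q|_S$ anticommuting with $I$.
\end{Def}

\begin{Th}\label{mainThm}
There is a constant $c_0=c_0(n,\Lambda)>0$ with the following property. Let $g_S$
be complete and uniformly analytic with constant $\Lambda$, and let $0<c<c_0$.
Let $L\to S$ be a Hermitian line bundle with a unitary connection whose first
Chern form is $\omega_S/(\pi c)$.

Then there are regular data on a disc bundle $M\subset T^*S$ for which
$(\bar M,\bar g)$ is a complete, positive definite quaternionic K\"ahler manifold
with $\nu=-4$. It is diffeomorphic to the total space of $T^*S\otimes L^{-1}$, in
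such a way that the scalar action of $\mathrm U(1)$ is isometric. The zero section
is totally geodesic and totally complex. It inherits the complex structure of $S$
and the metric $g_S/(2c)$.
\end{Th}

Let $\tau:T^*S\to S$ be the projection, $(z^j,w_j)$ canonical holomorphic
coordinates, and
\[ \Omega:=\sum dz^j\wedge dw_j,\qquad E:=\sum w_j\p_{w_j},\qquad
|w|^2:=\sum g^{\bar kl}w_l\bar w_k,\]
where $\sum_kg_{j\bar k}g^{\bar kl}=\delta_j^l$. The theorem of Feix
\cite[Theorem A]{Fe} and Kaledin \cite{Ka} reads as follows. \emph{If $g_S$ is
real-analytic, then some neighbourhood of the zero section in $T^*S$ carries a
$\mathrm U(1)$-invariant hyper-K\"ahler metric which restricts to $g_S$, such that
$J_1$ is the natural complex structure and $\omega_2+i\omega_3=\Omega$.} A constant
factor in front of $\Omega$ can be absorbed by rescaling the fibres. Being
Ricci-flat and K\"ahler, the metric is real-analytic in holomorphic coordinates.

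We need to know how large this neighbourhood is. Kaledin also proves convergence
by majorants. The recursion below makes the dependence on $g_S$ easy to follow.

\begin{Prop}\label{FKProp}
There is $\delta=\delta(n,\Lambda)>0$ such that, if $g_S$ is uniformly analytic
with constant $\Lambda$, the set $U:=\{|w|<2\delta\}\subset T^*S$ carries a
$\mathrm U(1)$-invariant real-analytic function $\psi$, vanishing on the zero
section, for which
\[ \omega_1=\tau^*\omega_S+\tfrac i2\p\bar\p\psi,\qquad \omega_2+i\omega_3=\Omega\]
are the K\"ahler forms of a hyper-K\"ahler metric $g$ on $U$. Moreover, with
$\mu:=E\psi$,
\begin{equation}\label{boundsEq}
g\ge\tfrac12\tau^*g_S,\qquad \mu\ge\tfrac12|w|^2,\qquad E\mu\ge\tfrac12|w|^2 .
\end{equation}
\end{Prop}

\pf Near a point of the zero section write the first K\"ahler form of the
Feix--Kaledin metric as $\frac i2\p\bar\p\cK$. After averaging, $\cK$ is
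$\mathrm U(1)$-invariant. Hence
\[ \cK=\cK_0+\psi,\qquad \psi=\sum_{m\ge1}\psi_m,\]
where $\cK_0$ is a potential of $\omega_S$ and $\psi_m$ is a polynomial of bidegree
$(m,m)$ in $(w,\bar w)$. An invariant pluriharmonic function does not depend on
$w$. So the $\psi_m$ do not depend on the choice of $\cK$ and are globally defined
functions on $T^*S$. We write $\p_{\bar k}=\p_{\bar z^k}$ and
$\{u,v\}=\sum(\p_{z^j}u\,\p_{w_j}v-\p_{w_j}u\,\p_{z^j}v)$.

\claim{1} $\psi_1=|w|^2$ and, for $m\ge2$,
\begin{equation}\label{recEq}
m^2\psi_m=-\sum_{\substack{a+b=m\\ a,b\ge1}}\ \sum_{k,l}
b\,g^{\bar kl}w_l\,\{\p_{\bar k}\psi_a,\psi_b\}.
\end{equation}

Let $H$ be the complex Hessian of $\cK$ and $O$ the constant matrix of $\Omega$, so
that $g(u,v)=\mathrm{Re}(u^tH\bar v)$ and $\Omega(u,v)=u^tOv$. The equation
$g(J_2\cdot,\cdot)=\mathrm{Re}\,\Omega$ gives $J_2u=-\bar H^{-1}O\bar u$. Thus
$J_2^2=-\mathrm{Id}$ amounts to $H^tOH=O$. One block of this equation is
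$\{\p_{\bar k}\cK,\p_{\bar w_l}\cK\}=\delta_{kl}$. Multiply it by $\bar w_l$ and sum
over $l$. Since $\bar E\cK=E\cK=\mu$, we get $\{\p_{\bar k}\cK,\mu\}=\bar w_k$, that is,
\[ \sum_jg_{j\bar k}\,\p_{w_j}\mu+\{\p_{\bar k}\psi,\mu\}=\bar w_k .\]
Contraction with $g^{\bar kl}w_l$ gives
$E\mu+\sum g^{\bar kl}w_l\{\p_{\bar k}\psi,\mu\}=|w|^2$. As $\mu=\sum m\psi_m$,
comparing bidegrees proves Claim 1.

Fix a chart as in Definition \ref{uaDef} and replace $\bar z,\bar w$ by independent
variables $z',w'$. By Claim 1 and induction, each $\psi_m$ extends holomorphically
to all $(z,z',w,w')\in\Delta^{2n}\times\bC^{2n}$.

\claim{2} There is $B=B(n,\Lambda)$ such that $|\psi_m|\le B^m$ whenever all $4n$
variables have modulus at most $\frac12$.

We use Nagumo's norms \cite{Na}. For $x\in\Delta^{4n}$ let $d(x)=1-\max|x_j|$, and
for holomorphic $u$ and an integer $r\ge0$ put
$\|u\|_r=\sup_{\Delta^{4n}}d^{\,r}|u|$. Then $\|uv\|_{r+s}\le\|u\|_r\|v\|_s$, and every
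first partial derivative satisfies
\[ \|\p u\|_{r+1}\le3(r+1)\|u\|_r .\]
This is Cauchy's estimate on a disc of radius $d(x)/(r+1)$, together with
$(1+1/r)^r\le3$. For $r=0$ one lets the radius tend to $d(x)$. With
$N_m:=m^2\|\psi_m\|_{3m-3}$ it follows that
\[ \|\p\p\psi_a\|_{3a-1}\le81N_a,\qquad b\,\|\p\psi_b\|_{3b-2}\le9N_b .\]
In \eqref{recEq} there are $n$ values of $k$, each bracket has $2n$ terms, and
$|\sum_lg^{\bar kl}w_l|\le n\Lambda$. Since $(3a-1)+(3b-2)=3m-3$, we obtain
\[ N_1\le n\Lambda,\qquad N_m\le C\sum_{a+b=m}N_aN_b,\qquad C:=1458\,n^3\Lambda .\]
Comparison with the recursion for the Catalan numbers gives
$N_m\le(4C)^{m-1}(n\Lambda)^m$. This proves Claim 2 with $B=32\,Cn\Lambda$.

By homogeneity, $|\psi_m|\le(4Bs^2)^m$ if $|z^j|,|z'^j|\le\frac12$ and
$|w_j|,|w'_j|\le s$. Taking $4Bs^2=\frac12$, we see that $\psi=\sum\psi_m$ converges
to a holomorphic function bounded by $1$ on a polydisc which depends only on $n$
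and $\Lambda$. These bounds and Cauchy's estimates show that, over the centre $z=0$,
\[ H(0,w)=H(0,0)+O(|w|),\qquad \mu=|w|^2+O(|w|^4),\qquad E\mu=|w|^2+O(|w|^4),\]
with constants depending only on $n$ and $\Lambda$. The matrix $H(0,0)$ is block
diagonal, with blocks given by $g_S$ and the dual metric, so it is bounded below
by $\Lambda^{-1}$. Every point of $S$ is the centre of such a chart. Hence, for
small $\delta(n,\Lambda)$, the series defines a real-analytic function on $U$, the
form $\omega_1$ is the K\"ahler form of a positive definite metric $g$ on $U$, and
\eqref{boundsEq} holds.

Define $J_2,J_3$ on $U$ by $\omega_\alpha=g(J_\alpha\cdot,\cdot)$. The quaternionic
relations are real-analytic equations which hold near the zero section. As $U$ is
connected, they hold on $U$. By Hitchin's lemma, $g$ is hyper-K\"ahler.
\qed

\noindent{\it Proof of Theorem \ref{mainThm}:\ \ }
Put $c_0:=\delta^2/2$. On $U$ let $Z=2i(E-\bar E)$ be the generator of
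$w\mapsto e^{2it}w$. It is a Killing vector field with $\cL_Z\Omega=2i\Omega$, so
$\cL_ZJ_2=-2J_3$. From $E\psi=\bar E\psi=\mu$ we get $\iota_Z\omega_1=-d\mu$. We may
therefore take
\[ f:=\mu-c,\qquad M:=\{f<0\}\subset U .\]
By \eqref{boundsEq}, the set $\{f\le0\}$ is contained in $\{|w|<\delta\}$, and
$-c\le f<0$ on $M$. In particular $f_1<0$ on $M$. Note that $Z$ vanishes along the
zero section.

Let $P_S$ be the unit circle bundle of $L$, with connection form $i\alpha$. The
hypothesis on the Chern form says that $d\alpha=-\frac2c\omega_S$. We let
$t\in\bR/\pi c\bZ$ act on $P_S$ by $e^{-2it/c}$. For this action
$\theta_S:=-\frac c2\alpha$ is a connection with $d\theta_S=\omega_S$. On
$P:=P_S\times_SU$ put
\[ \theta_1:=\theta_S+\tfrac i4(\bar\p-\p)\psi,\qquad \eta:=\theta_1-\tfrac12\beta_0 .\]
Then $d\theta_1=\omega_1$, so that $(P,\eta)$ is as in Section \ref{conifSec}.

\claim{1} The data are regular, and the quotient $\bar M$ of $P|_M$ is
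diffeomorphic to $T^*S\otimes L^{-1}$.

Let $Z$ act on $P$ through the second factor. Then $\theta_1(Z)=\mu$. As $Z_1$ is
the lift of $Z$ with $\theta_1(Z_1)=f$, it equals $Z-cX_P$. Its flow is
\[ (u,w)\mapsto(e^{2it}u,e^{2it}w),\]
which is a free action of $\bR/\pi\bZ$. Its orbits are the fibres of
$(u,w)\mapsto w\otimes u^{-1}$, where $u^{-1}\in L^{-1}$ is dual to $u$.

By \eqref{boundsEq}, $\mu$ has positive radial derivative off the zero section, and
it reaches the value $c$ on every ray in $U$. The smooth map
$w\mapsto(c-\mu(w))^{-1/2}w$ preserves rays, has positive radial derivative and is a
local diffeomorphism along the zero section. It is therefore a
$\mathrm U(1)$-equivariant diffeomorphism $M\to T^*S$. This proves Claim 1.

\claim{2} $(\bar M,\bar g)$ is complete.

By \eqref{lowerEq} and \eqref{boundsEq}, $g_f$ is positive definite on $M$ and
\[ g_f\ \ge\ \frac1{4c}\,\tau^*g_S+\frac14\,(d\log|f|)^2 .\]
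Thus $(\tau,\log|f|):M\to S\times\bR$ is a Lipschitz map to a complete manifold. It
is also proper. Indeed, for compact $K\subset S$, the preimage of $K\times[a,b]$ is
a closed subset of the compact set $\tau^{-1}(K)\cap\{|w|\le\delta\}$. So $g_f$ is
complete, and Theorem \ref{complThm} proves Claim 2. It also gives $\nu=-4$.

The principal action on $P$ preserves all the data. It induces an isometric action
on $\bar M$, which corresponds to the scalar action of $\mathrm U(1)$. The zero
section is its fixed point set and hence totally geodesic. Along the zero section
of $T^*S$ we have $Z=0$ and $f=-c$, so that $g_f=g/(2c)$. The identification given
by $\ker\eta$ matches the tangent spaces of the two zero sections. The remaining
assertions follow, since $J_1$ is invariant under $Z$ and the zero section of $T^*S$
is $J_1$-complex and $\Omega$-Lagrangian.
\qed

\noindent{\bf Remark:} The data just constructed are regular on all of $U$, and
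$f_1<0$ on $\{f\le0\}$. By Theorem \ref{conifThm} the cone over $\bar M$ therefore
extends smoothly through its light cone. For $n\ge2$, Proposition \ref{qcProp}
shows that the boundary at infinity, which is the sphere bundle of
$T^*S\otimes L^{-1}$, is a quaternionic contact manifold.

\section{Application to projective and Stein manifolds}

\begin{Cor}\label{projCor}
Let $S$ be a connected projective manifold, $L$ an ample line bundle and $g_S$ any
real-analytic K\"ahler metric with $[\omega_S]=c_1(L)$. For all sufficiently large
$k$, the total space of $T^*S\otimes L^{-k}$ carries a complete quaternionic K\"ahler
metric with $\nu=-4$, for which the zero section is totally geodesic, totally complex
and isometric to $(S,\frac{\pi k}2g_S)$.

In particular, a compact connected complex manifold is a totally geodesic, totally
complex submanifold of a complete quaternionic K\"ahler manifold of negative scalar
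curvature if and only if it is projective.
\end{Cor}

\pf A real-analytic K\"ahler metric on a compact manifold is uniformly analytic, as
one sees by translating and rescaling finitely many charts. Apply Theorem
\ref{mainThm} to $L^k$ and $c=1/(\pi k)$. Metrics $g_S$ as in the statement exist:
take a multiple of the Fubini--Study metric for the embedding given by a power of $L$.

The converse is well known, cf.\ \cite{Bo}. Along such a submanifold the covariant
derivatives of $I$ anticommute with $I$ and preserve $TS$, so they vanish. Thus $S$
is K\"ahler. The curvature of the oriented plane bundle $I^\perp\subset Q|_S$ is a
non-zero constant multiple of the K\"ahler form \cite[Chapter 14]{Be}, and Kodaira's
embedding theorem applies.
\qed

For $S=\bC P^1$ the manifolds in Corollary \ref{projCor} are line bundles of large
negative degree, on which complete self-dual Einstein metrics are known \cite{Pe,CS}.

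\begin{Th}\label{SteinThm}
Let $S$ be a connected Stein manifold of complex dimension $n\ge1$. Then the total
space of $T^*S$ carries a complete quaternionic K\"ahler metric of negative scalar
curvature, for which $S$ is totally geodesic and totally complex. This metric is not
locally homogeneous. If $n\ge2$, its holonomy group is $\mathrm{Sp}(n)\mathrm{Sp}(1)$.
\end{Th}

Since nothing is assumed about $S$ at infinity, we have to construct a uniformly
analytic metric. As in Greene's construction of Riemannian metrics of bounded
curvature \cite{Gr}, we enlarge a given metric very quickly. Here this has to be done
through a K\"ahler potential, and with control in the complex domain.

\begin{Lem}\label{growthLem}
There is an absolute constant $C_1$ with the following property. For every
non-decreasing $A:[0,\infty)\to[1,\infty)$ there is an entire function $F$, real on
$\bR$, such that for all $t\ge0$ we have $F(t)\ge A(t)^{12}$, $F'(t)>0$ and
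\[ |F(\zeta)|\le C_1F(t)\qquad\mbox{whenever}\qquad|\zeta-t|\le\tfrac16F(t)^{-1/12}.\]
\end{Lem}

\pf Let $t_1\le t_2\le\cdots$ be the sequence in which each integer $j\ge0$ occurs
$\lceil A(j+1)^{12}\rceil$ times, and put
\[ F(\zeta):=\sum_{k\ge1}k^{11}e^{k(\zeta-t_k)} .\]
This function is entire, because $t_k\to\infty$. Clearly $F'(t)>0$ and
$F(t)\ge\#\{k\,|\,t_k\le t\}\ge A(t)^{12}$.

Fix $t\ge0$ and put $\kappa=F(t)^{1/12}\ge1$ and $m=\lceil2\kappa\rceil\le3\kappa$. If
$t_m\le t+1/m$, then
\[ F(t)\ge e^{-1}\sum_{k\le m}k^{11}\ge\frac{m^{12}}{12e}>\kappa^{12},\]
which is absurd. So $t_k>t+1/m$ for all $k\ge m$. For
$|\zeta-t|\le1/(6\kappa)\le1/(2m)$ we conclude that
\[ |F(\zeta)|\le e^{1/2}F(t)+\sum_{k>m}k^{11}e^{-k/(2m)} .\]
Since $k^{11}e^{-k/(4m)}\le11!\,(4m)^{11}$ and $\sum_{k\ge1}e^{-k/(4m)}\le4m$, the last
sum is at most $11!\,(4m)^{12}\le11!\,12^{12}F(t)$.
\qed

\begin{Prop}\label{SteinProp}
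Every connected Stein manifold $S$ of dimension $n\ge1$ carries a complete, uniformly
analytic K\"ahler metric with exact K\"ahler form, whose curvature tends to zero at
infinity but does not vanish identically.
\end{Prop}

\pf Embed $S$ as a closed complex submanifold of $\bC^N$ passing through $0$. Near
$x\in S$, it is a graph over its affine tangent space. Unitary coordinates $u$ on that
space give an injective holomorphic parametrisation $\phi_x$, with $\phi_x(0)=x$ and
isometric differential at $0$. Put
\[ t:=|x|^2,\qquad s(u,u'):=\sum_{a=1}^N\phi_x^a(u)\,\overline{\phi_x^a(\bar u')}.\]
The function $s$ is holomorphic and $s(u,\bar u)=|\phi_x(u)|^2$. Since bounded closed
subsets of $S$ are compact, there is a non-decreasing unbounded function $A\ge A_0$
such that the following holds for every $x$. The map $\phi_x$ is defined on the
polydisc of radius $1/A(t)$. On the polydisc of the same radius in $\bC^{2n}$, the
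first and second partial derivatives of $s$ are bounded by $A(t)$, and
$|s-t|\le A(t)\max_j(|u_j|,|u_j'|)$. The constant $A_0\ge1$ will be fixed below. The
constants $C_2,C_3,C_4$ will depend only on $n$.

Let $F$ be given by Lemma \ref{growthLem}, let $\chi$ be its primitive with $\chi(0)=0$,
and put
\[ \omega_S:=\tfrac i2\p\bar\p\,\chi(|z|^2)\big|_S .\]
As $F\ge1$ and $F'>0$, the associated metric $g_S$ dominates the metric induced from
$\bC^N$. So it is complete. In the chart $\phi_x$ its matrix is $\gamma(u,\bar u)$, where
\[ \gamma_{jk}=F(s)\,\p_{u_j}\p_{u'_k}s+F'(s)\,\p_{u_j}s\,\p_{u'_k}s .\]

Let $\kappa:=F(t)^{1/12}\ge A(t)$. On the polydisc of radius $R:=1/(12\kappa^2)$ we
have $|s-t|\le1/(12\kappa)$. The lemma and Cauchy's estimate give
$|F(s)|\le C_1\kappa^{12}$ and $|F'(s)|\le12C_1\kappa^{13}$ there. Hence
$\|\gamma\|\le C_2\kappa^{15}$. By the Schwarz lemma,
\begin{equation}\label{SchwarzEq}
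\|\gamma-\gamma(0)\|\le C_3\kappa^{17}\rho
\qquad\mbox{on the polydisc of radius }\rho\le R .
\end{equation}
On the other hand, the Hermitian matrix $\gamma(0)$ is bounded below by
$F(t)=\kappa^{12}$. So there is a matrix $B$ with $B^t\gamma(0)\bar B=1$ and
$\|B\|\le\kappa^{-6}$. We substitute $u=By$, $u'=\bar By'$. This maps $\Delta^{2n}$ into
the polydisc of radius $\sqrt n\,\kappa^{-6}$, which is at most $R$ if
$A_0\ge12\sqrt n$. By \eqref{SchwarzEq}, the matrix of the metric in the new
coordinates satisfies
\begin{equation}\label{closeEq}
\|B^t\gamma(By,\bar By')\bar B-1\|\le
\kappa^{-12}\cdot C_3\kappa^{17}\cdot\sqrt n\,\kappa^{-6}=\frac{C_4}\kappa
\qquad\mbox{on }\Delta^{2n}.
\end{equation}
With $A_0:=\max(12\sqrt n,2C_4)$, the metric is therefore uniformly analytic with
constant $2$. By \eqref{closeEq} and Cauchy's estimates, the norm of the curvature
tensor at $x$ is $O(1/\kappa)$. It tends to zero as $|x|\to\infty$.

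Finally, at $x=0$ we have $\phi_0(u)=(u,h(u))$ in suitable unitary coordinates, where
$h=h_2+O(|u|^3)$ with $h_2$ quadratic. The potential is
\[ F(0)|u|^2+F(0)|h_2(u)|^2+\tfrac12F'(0)|u|^4+O(|u|^5).\]
It has no cubic terms and a non-zero term of bidegree $(2,2)$. So the curvature does
not vanish at $0$.
\qed

\noindent{\it Proof of Theorem \ref{SteinThm}:\ \ }
Endow $S$ with the metric of Proposition \ref{SteinProp}. As $\omega_S$ is exact, the
trivial line bundle has a unitary connection with first Chern form $\omega_S/(\pi c)$
for every $c>0$. Theorem \ref{mainThm} yields a complete metric $\bar g$ on $T^*S$ for
which $S$ is totally geodesic and totally complex.

Suppose that $\bar g$ is locally homogeneous. Then its local Killing vector fields span
every tangent space. Their tangential parts along the totally geodesic submanifold $S$
are local Killing vector fields of $g_S$, and they span $TS$. Hence the curvature tensor
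of $g_S$ has constant norm. As $S$ is non-compact, this contradicts Proposition
\ref{SteinProp}.

In particular $\bar g$ is not locally symmetric. For $n\ge2$, a quaternionic K\"ahler
metric of non-zero scalar curvature is locally irreducible \cite[Chapter 14]{Be}. By
Berger's classification \cite[Chapter 10]{Be}, the holonomy group is then all of
$\mathrm{Sp}(n)\mathrm{Sp}(1)$.
\qed

\begin{Cor}\label{homCor}
Let $n\ge2$. Every connected countable CW complex $K$ of dimension at most $n$ is
homotopy equivalent to a complete quaternionic K\"ahler manifold of dimension $4n$ and
negative scalar curvature, which is not locally homogeneous and has holonomy group
$\mathrm{Sp}(n)\mathrm{Sp}(1)$. In particular, every countable group is the fundamental
group of such a manifold, in every dimension $4n\ge8$.
\end{Cor}

\pf By Theorem \ref{SteinThm} it suffices to find a Stein manifold of complex dimension
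$n$ which is homotopy equivalent to $K$. This is a standard consequence of the following
theorem, due to Eliashberg \cite{El} for $n\ge3$ and to Gompf \cite{Go} for $n=2$, see
also \cite[Chapter 1]{CE}: \emph{an open almost complex $2n$-manifold with an exhausting
Morse function without critical points of index greater than $n$ is homeomorphic to a
Stein manifold.} We recall the deduction.

We may assume that $K$ has a single vertex $K_0$ and is the union of finite subcomplexes
$K_0\subset K_1\subset\cdots$, each obtained from the previous one by attaching at most
one cell. Starting from a disc, we construct compact stably parallelised $2n$-manifolds
$W_j\subset\mathrm{int}\,W_{j+1}$, built from handles of index at most $n$, and compatible
homotopy equivalences $K_j\to W_j$.

Suppose that the next cell has dimension $r\le n$. Up to homotopy, $W_j$ arises from
$\p W_j$ by attaching cells of dimension at least $n$. So the attaching map
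$S^{r-1}\to W_j$ can be deformed into $\p W_j$, and then to an embedding, because
$2(r-1)<2n-1$. Its normal bundle in $\p W_j$ is stably trivial of rank $2n-r\ge r$, hence
trivial. As $\pi_{r-1}\mathrm O(2n-r)\to\pi_{r-1}\mathrm O$ is onto, it has a framing for
which the stable parallelisation extends over the corresponding $r$-handle. Adding this
handle and a collar gives $W_{j+1}$, and the homotopy equivalence extends to $K_{j+1}$.
If there is no next cell, we add only a collar.

The union of the $W_j$ is homotopy equivalent to $K$ and has a Morse function of the
required kind. It is open and stably parallelisable, hence parallelisable, and so almost
complex. This proves the first assertion. The second follows by taking for $K$ the
two-dimensional complex of a countable presentation.
\qed

Conversely, every manifold has the homotopy type of a countable finite-dimensional CW
complex and, if connected, a countable fundamental group. The classes of homotopy types
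and of groups realised in Corollary \ref{homCor} are therefore the largest possible.

\begin{thebibliography}{ACDM}

\bibitem[Al]{Al} D.V.\ Alekseevsky, {\it Classification of quaternionic spaces with a
transitive solvable group of motions}, Math.\ USSR Izv.\ 9 (1975).

\bibitem[ACDM]{ACDM} D.V.\ Alekseevsky, V.\ Cort\'es, M.\ Dyckmanns and T.\ Mohaupt,
{\it Quaternionic K\"ahler metrics associated with special K\"ahler manifolds},
J.\ Geom.\ Phys.\ 92 (2015), arXiv:1305.3549.

\bibitem[ACM]{ACM} D.V.\ Alekseevsky, V.\ Cort\'es and T.\ Mohaupt, {\it Conification of
K\"ahler and hyper-K\"ahler manifolds}, Comm.\ Math.\ Phys.\ 324 (2013), arXiv:1205.2964.

\bibitem[Be]{Be} A.L.\ Besse, {\it Einstein manifolds}, Springer, 1987.

\bibitem[Bi]{Bi} O.\ Biquard, {\it M\'etriques d'Einstein asymptotiquement sym\'etriques},
Ast\'erisque 265 (2000).

\bibitem[Bo]{Bo} A.\ Bor\'owka, {\it Quaternion-K\"ahler manifolds near maximal fixed
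points sets of $S^1$-symmetries}, arXiv:1904.08474.

\bibitem[BC]{BC} A.\ Bor\'owka and D.M.J.\ Calderbank, {\it Projective geometry and the
quaternionic Feix--Kaledin construction}, arXiv:1512.07625.

\bibitem[CS]{CS} D.M.J.\ Calderbank and M.A.\ Singer, {\it Einstein metrics and complex
singularities}, Invent.\ Math.\ 156 (2004).

\bibitem[CY]{CY} S.-Y.\ Cheng and S.-T.\ Yau, {\it On the existence of a complete K\"ahler
metric on non-compact complex manifolds and the regularity of Fefferman's equation},
Comm.\ Pure Appl.\ Math.\ 33 (1980).

\bibitem[CE]{CE} K.\ Cieliebak and Y.\ Eliashberg, {\it From Stein to Weinstein and back},
AMS Colloquium Publications 59, 2012.

\bibitem[CDS]{CDS} V.\ Cort\'es, M.\ Dyckmanns and S.\ Suhr, {\it Completeness of
projective special K\"ahler and quaternionic K\"ahler manifolds}, in: Special metrics and
group actions in geometry, Springer, 2017.

\bibitem[CHM]{CHM} V.\ Cort\'es, X.\ Han and T.\ Mohaupt, {\it Completeness in
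supergravity constructions}, Comm.\ Math.\ Phys.\ 311 (2012).

\bibitem[CRT]{CRT} V.\ Cort\'es, M.\ R\"oser and D.\ Thung, {\it Complete quaternionic
K\"ahler manifolds with finite volume ends}, Ann.\ Inst.\ Fourier 75 (2025), 475--521.

\bibitem[Dy]{Dy} M.\ Dyckmanns, {\it The hyper-K\"ahler/quaternionic K\"ahler
correspondence and the geometry of the c-map}, Dissertation, Universit\"at Hamburg, 2015.

\bibitem[El]{El} Y.\ Eliashberg, {\it Topological characterization of Stein manifolds of
dimension $>2$}, Internat.\ J.\ Math.\ 1 (1990).

\bibitem[Fe]{Fe} B.\ Feix, {\it Hyperk\"ahler metrics on cotangent bundles},
J.\ Reine Angew.\ Math.\ 532 (2001).

\bibitem[Ga]{Ga} K.\ Galicki, {\it Multi-centre metrics with negative cosmological
constant}, Class.\ Quantum Grav.\ 8 (1991).

\bibitem[Go]{Go} R.E.\ Gompf, {\it Handlebody construction of Stein surfaces},
Ann.\ of Math.\ 148 (1998).

\bibitem[Gr]{Gr} R.E.\ Greene, {\it Complete metrics of bounded curvature on noncompact
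manifolds}, Arch.\ Math.\ 31 (1978).

\bibitem[Ha]{Ha} A.\ Haydys, {\it HyperK\"ahler and quaternionic K\"ahler manifolds with
$S^1$-symmetries}, J.\ Geom.\ Phys.\ 58 (2008).

\bibitem[Hi1]{Hi1} N.J.\ Hitchin, {\it The self-duality equations on a Riemann surface},
Proc.\ London Math.\ Soc.\ 55 (1987).

\bibitem[Hi2]{Hi2} N.J.\ Hitchin, {\it On the hyperk\"ahler/quaternion K\"ahler
correspondence}, Comm.\ Math.\ Phys.\ 324 (2013), arXiv:1210.0424.

\bibitem[Ka]{Ka} D.\ Kaledin, {\it Hyperk\"ahler structures on total spaces of holomorphic
cotangent bundles}, arXiv:alg-geom/9710026.

\bibitem[Le]{Le} C.\ LeBrun, {\it On complete quaternionic-K\"ahler manifolds},
Duke Math.\ J.\ 63 (1991), 723--743.

\bibitem[MS]{MS} O.\ Macia and A.\ Swann, {\it Twist geometry of the c-map},
Comm.\ Math.\ Phys.\ 336 (2015), arXiv:1404.0785.

\bibitem[Na]{Na} M.\ Nagumo, {\it \"Uber das Anfangswertproblem partieller
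Differentialgleichungen}, Japan.\ J.\ Math.\ 18 (1942).

\bibitem[Pe]{Pe} H.\ Pedersen, {\it Einstein metrics, spinning top motions and monopoles},
Math.\ Ann.\ 274 (1986).

\bibitem[Sw]{Sw} A.\ Swann, {\it HyperK\"ahler and quaternionic K\"ahler geometry},
Math.\ Ann.\ 289 (1991).

\end{thebibliography}

\end{document}
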